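\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ham}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\least}{\mathbf{m}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Rigidity of Minimizing Cycles]{Rigidity of Minimizing Cycles in Quaternionic Grassmannians and Symplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all homologically volume-minimizing cycles in the quaternionic Grassmannians and in the groups $Sp(n)$. They are the sums of Schubert varieties in which nothing cancels in homology. When one of these spaces is a factor of a Riemannian product, the minimizing cycles of the product split accordingly.
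\end{abstract}

\maketitle

\section{Introduction}

The rigidity of minimal submanifolds of a compact symmetric space can be studied locally or globally. The local theory goes back to Simons \cite{Si}, and Clarke \cite{C} used it to show that a rank-one factor other than the Cayley plane is isolated, up to congruence, among minimal submanifolds. The global problem is to find all the cycles of least volume in each homology class. In rank one this is understood through work of Berger \cite{Be}, Lawson and Simons \cite{LS}, Ohnita \cite{O1} and others. Torralbo and Urbano \cite{TU} and Chen and Ramirez-Luna \cite{CR} showed further that stable closed minimal submanifolds of a product split when one factor is a sphere of dimension at least three, a quaternionic projective space or the Cayley plane.

In higher rank the known results concern particular classes. Wirtinger's inequality treats the effective classes of Hermitian symmetric spaces. Thi \cite{T} developed the use of invariant forms, and Tasaki \cite{Ta} found calibrated cycles of dimension and codimension three in simple Lie groups; see also Liu \cite{Li}. Gluck, Morgan and Ziller \cite{GMZ} and Gluck, Mackenzie and Morgan \cite{GMM} studied the Euler and first Pontryagin forms of real Grassmannians. The obstacle in all of this work is that the comass of an invariant form is hard to compute. L\^e \cite{Le} used integral geometry to treat the inclusions $\Gr_k(\mathbb F^{k+m})\subseteq \Gr_l(\mathbb F^{l+m})$. She conjectured that every canonically embedded sub-Grassmannian over $\mathbb F=\mathbb R$, $\C$ or $\Ham$ minimizes volume in its class mod $2$.

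Here we solve the global problem, in every homology class, for two families of irreducible symmetric spaces of arbitrary rank. The Schubert varieties of the quaternionic Grassmannian $\Gr_p(\Ham^n)$ are the sets
\[
\{W;\ \dim (W\cap E_i)\geq i \text{ for } 1\leq i\leq p\},
\]
where $0\neq E_1\subsetneq\dots\subsetneq E_p$ are subspaces of $\Ham^n$. Those of $Sp(n)$ are the two-sided translates of the sets $\bigcup_{E\in\Omega}Sp(E)$, where $\Omega$ is a Schubert variety of some $\Gr_r(\Ham^n)$ and $Sp(E)$ is the subgroup that fixes $E^\perp$ pointwise. They include the subgroups $Sp(r)$ and, for $r=1$, the Pontryagin cycles. Most Schubert varieties are singular. They fall into finitely many congruence classes, or \emph{types}, and representatives $X_\lambda$ of the types form a basis of the integral homology.

\begin{thm}\label{T:intro}
Let $X$ be $\Gr_p(\Ham^n)$ or $Sp(n)$, with its symmetric metric. An integral cycle in $X$ has least mass in its homology class if and only if it is a finite integer combination of Schubert varieties in which varieties of the same type have coefficients of the same sign. The least mass in the class $\sum c_\lambda[X_\lambda]$ is therefore
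\[
\sum_\lambda |c_\lambda|\vol(X_\lambda).
\]
Each Schubert variety is calibrated by a parallel form. Up to congruence it is the only minimizer in its integral class, and also in its class mod $2$.
\end{thm}

We obtain this from Theorems \ref{T:main}, \ref{T:mod2} and \ref{T:comass}. The first of these allows $X$ to be a factor of an arbitrary closed Riemannian product. The second contains the quaternionic case of L\^e's conjecture; we do not settle the real or complex case. The third gives the comass of every invariant form on $X$. In Section \ref{S:smooth} we show that a closed connected submanifold of $X$ that is merely a local minimum of volume is a sub-Grassmannian or a translate of some $Sp(r)$, and that these submanifolds are isolated in the sense of \cite{C}.

The proof uses a non-compact group $G$ of transformations of $X$. Averaging the second variation over the vector fields of such a group is the method of Lawson and Simons \cite{LS}. It was applied to further symmetric spaces by Ohnita \cite{O1,O2}; see also \cite{LL}. We read the average as a Laplacian, so that the volume of the translates of any cycle is a superharmonic function on the symmetric space of $G$. For a minimizer this function must be constant. That is much stronger than stability, and it determines the tangent planes. The final passage from tangent planes to Schubert varieties is a prolongation argument of the kind made for complex Schubert varieties by Bryant \cite{Br}, Hong \cite{Ho} and Robles and The \cite{RT}. We prove directly the case that we need.

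\section{Preliminaries}\label{S:prelim}

We begin with a common description of the two families. Quaternionic vector spaces are right modules, and $\mathfrak{sp}(n)$ is the space of skew-Hermitian quaternionic matrices with the inner product $\langle x,y\rangle=\re\tr(xy^*)$.

For $X=\Gr_p(\Ham^n)$ we take $G=GL(n,\Ham)$ and $K=Sp(n)$. We divide the indices into two \emph{blocks}, $\{1,\dots,p\}$ and $\{p+1,\dots,n\}$. Let $L$ be the group of invertible block-diagonal matrices, and let $V\subseteq\mathfrak{sp}(n)$ consist of the matrices
\[
x=\begin{pmatrix}0&-z^*\\ z&0\end{pmatrix},\qquad z:\Ham^p\to\Ham^{n-p}.
\]
We identify $x$ with the graph of $z$, which is a point of $X$.

For $X=Sp(n)$ we identify $\gamma\in X$ with the subspace $\{(v,w);\ v-w=\gamma(v+w)\}$ of $\Ham^n\oplus\Ham^n$. These are the maximal isotropic subspaces of the form $v^*w+w^*v$. Let $G=Sp(n,n)$ be the group of this form. Its subgroup $K=G\cap Sp(2n)$ acts by left and right translations. In this case $\{1,\dots,n\}$ is a single block, $L=GL(n,\Ham)$ and $V=\mathfrak{sp}(n)$. We identify $x\in V$ with its graph.

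In both cases $G$ is connected, $V$ is a chart of $X$ centred at a point $o$, and $G$ acts on the chart by rational maps. Among them are
\begin{equation}\label{E:maps}
x\mapsto x+y,\qquad x\mapsto lxl^*,\qquad x\mapsto x(1+yx)^{-1}\qquad (y\in V,\ l\in L).
\end{equation}
The last two kinds generate the stabilizer $G_o$, which therefore acts on $T_oX=V$ through $L$. We have $G=KG_o$, and $K_o=L\cap Sp(n)$ acts irreducibly on $V$. We give $X$ the $K$-invariant metric that equals $\langle\,,\rangle$ at $o$. The scale does not affect our main results.

Let $\mathfrak p$ be the space of Hermitian matrices in the Lie algebra of $G$. The trace form splits it orthogonally as $\mathfrak p_0+\mathfrak p_1$. Here $\mathfrak p_0$ is identified with the Hermitian matrices $Z$ in the Lie algebra $\mathfrak l$ of $L$, acting by $x\mapsto Zx+xZ$. An element of $\mathfrak p_1$ is the sum of a Killing field and a field $x\mapsto xyx$. We scale the trace form so that $|Z|^2=\re\tr Z^2$ on $\mathfrak p_0$. This makes $K\backslash G$ a Riemannian symmetric space, with Laplacian
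\[
\Delta F(g)=\sum_Z\frac{d^2}{dt^2}\Big|_{t=0}F(e^{tZ}g),
\]
the sum being over an orthonormal basis of $\mathfrak p$.

For an unordered pair $ij$, possibly with $i=j$, let $V_{ij}\subseteq\mathfrak{sp}(n)$ consist of the matrices supported in the entries $(i,j)$ and $(j,i)$. The pair is \emph{admissible} if $V_{ij}\subseteq V$.

\begin{defn}
A \emph{diagram} is a set $\lambda$ of admissible pairs that is closed under lowering an index within its block. We put $V_\lambda=\bigoplus_{ij\in\lambda}V_{ij}$ and let $X_\lambda$ be the closure of $V_\lambda$ in $X$. For $g\in G$ we call $gX_\lambda$ a \emph{Schubert variety} of type $\lambda$, and the image of $V_\lambda\subseteq T_oX$ under $g_*$ a \emph{Schubert plane} of type $\lambda$.
\end{defn}

We recall some standard facts about the Bruhat decomposition \cite{Tk,DKV}. A minimal parabolic subgroup $B\subseteq G$ has $\binom np$ orbits in the Grassmannian and $2^n$ in $Sp(n)$. They are translates of the cells $V_\lambda$, one for each diagram, and their closures are the sets described in the introduction. Since $G=KB$, every Schubert variety of type $\lambda$ is $kX_\lambda$ for some $k\in K$. The cells are semialgebraic and so have finite volume. Their number is the total Betti number of $X$, so the cellular boundary operator vanishes. Thus, once the $V_\lambda$ are oriented, the $X_\lambda$ are integral cycles whose classes form a basis of $H_*(X;\Z)$.

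The upper triangular matrices in $L$ preserve $V_\lambda$. Hence $L\cdot V_\lambda=K_o\cdot V_\lambda$, and the Schubert planes of type $\lambda$ form a single $K$-orbit.

For a Schubert variety $S$ of type $\lambda$, let $S^\circ$ be the union of the cells $gV_\lambda$ with $gX_\lambda=S$. This is a connected submanifold, open and dense in $S$, and it is an orbit of the stabilizer of $S$. We orient it so that $[S]=[X_\lambda]$. Any non-empty open piece of $S^\circ$ determines $S$. Indeed, if the rational map $g$ takes an open piece of $V_\lambda$ into $V_\mu$, then it takes a dense subset of $V_\lambda$ into $V_\mu$, and so $gX_\lambda\subseteq X_\mu$.

We shall calculate in complex coordinates. Quaternionic $n\times n$ matrices are the complex $2n\times2n$ matrices $x$ with $x^*J=Jx^T$, where $J$ is the direct sum of $n$ copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The complex trace is $2\re\tr$. Each index $i$ gives two complex indices $2i-1$ and $2i$, which we call \emph{twins}. We use the letters $a,b,c,d,e$ for complex indices and write $a'$ for the twin of $a$. We write $ab\in\lambda$ if the underlying pair belongs to $\lambda$, and $ab\in\lambda^{\mathrm c}$ if it is admissible but does not belong to $\lambda$.

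For $x\in\mathfrak{sp}(n)$ the matrix $s=xJ$ is symmetric, and $L$ acts by $s\mapsto lsl^T$. We associate to $x$ the quadratic form
\[
\hat x(u)=u^Tsu,\qquad u\in\C^{2n}.
\]
Then $V\otimes\C$ is spanned by the admissible monomials $u_au_b$, and $V_\lambda\otimes\C$ by those with $ab\in\lambda$. The algebra $\mathfrak l\otimes\C$ is spanned by the operators $u_c\partial_b$ with $b$ and $c$ in the same block.

Finally, let $T$ be a $k$-dimensional integral cycle, or a cycle mod $2$, that minimizes the mass $\mass$ in its homology class in a closed Riemannian manifold. Every class contains such a cycle \cite{F1}. Outside a closed set $\Sing T$ of Hausdorff dimension at most $k-2$, the support of $T$ is an embedded minimal submanifold $\Reg T$ with locally constant multiplicity. This is due to Almgren \cite{A,DS} for integral cycles and to Federer \cite{F2} for cycles mod $2$.

\section{Rigidity of Minimizing Cycles}

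Let $Y$ be a closed connected Riemannian manifold, possibly a point. We let $G$ act on $X\times Y$ through the first factor, and we write $\least(\beta)$ for the least mass in an integral homology class $\beta$. By the K\"unneth formula, each class in $H_k(X\times Y;\Z)$ is uniquely of the form $\sum_\lambda[X_\lambda]\times\beta_\lambda$.

\begin{thm}\label{T:main}
We have
\[
\least\Big(\sum_\lambda[X_\lambda]\times\beta_\lambda\Big)=\sum_\lambda\vol(X_\lambda)\,\least(\beta_\lambda).
\]
The minimizers in this class are exactly the finite sums $\sum_jS_j\times T_j$, with $S_j$ a Schubert variety of type $\lambda_j$ and $T_j$ an integral cycle in $Y$, such that for every $\lambda$
\[
\sum_{\lambda_j=\lambda}[T_j]=\beta_\lambda,\qquad \sum_{\lambda_j=\lambda}\mass(T_j)=\least(\beta_\lambda).
\]
\end{thm}

For a $k$-plane $\xi$ tangent to $X\times Y$, let $F_\xi(g)$ be the factor by which $g\in G$ multiplies volume in $\xi$. This is a positive real-analytic function on $K\backslash G$, and
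\begin{equation}\label{E:cocycle}
F_\xi(g_1g)=F_{g_*\xi}(g_1)F_\xi(g),\qquad \Delta F_\xi(g)=F_\xi(g)\,\Delta F_{g_*\xi}(1).
\end{equation}
We call $\xi$ \emph{harmonic} if $\Delta F_\xi\equiv0$.

Suppose that $\xi$ is based at a point of $\{o\}\times Y$. Let $A_1,\dots,A_k\in V$ be the components along $X$ of an orthonormal basis of $\xi$, and put
\[
Q=(\langle A_i,A_j\rangle),\qquad q(\xi)=\sum_i\hat A_i^{\,2}.
\]
The quartic form $q(\xi)$ is independent of the basis. We write $|q|$ for the Hermitian norm of its symmetric tensor of coefficients. We have $0\leq Q\leq 1$, and $Q^2=Q$ exactly when $\xi$ is the sum of a plane tangent to $X$ and a plane tangent to $Y$.

\begin{thm}\label{T:laplace}
For every such plane,
\[
\Delta F_\xi(1)=-4\tr(Q-Q^2)-3|q(\xi)|^2.
\]
\end{thm}

We postpone this calculation to Section \ref{S:proof}. Together with \eqref{E:cocycle} and the transitivity of $K$ on $X$, it shows that every $F_\xi$ is superharmonic on all of $K\backslash G$.

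\begin{lemma}\label{L:local}
Let $M\subseteq X\times Y$ be a minimal submanifold, not necessarily closed or connected, with a locally constant integrable weight $\theta>0$. Suppose that
\[
v(g)=\int_MF_{T_xM}(g)\,\theta(x)\,d\vol(x)
\]
has a local minimum at $g=1$. Then to each component of $M$ there corresponds a Schubert variety $S$ such that the component is locally the product of an open subset of $S^\circ$ and a submanifold of $Y$.
\end{lemma}

\begin{proof}
The function $v$ is smooth and superharmonic, so it is constant near $1$ by the strong maximum principle. For $g$ near $1$, the continuous non-positive function $x\mapsto\Delta F_{T_xM}(g)$ then has weighted integral zero, and so vanishes. By analyticity in $g$, every tangent plane of $M$ is harmonic.

By Theorem \ref{T:laplace}, each tangent plane splits as $\xi_1\oplus\xi_2$, with $\xi_1$ tangent to $X$ and $\xi_2$ tangent to $Y$. The two projections of $M$ have locally constant rank, so $M$ is locally a product $M_1\times M_2$. The submanifold $M_1\subseteq X$ is minimal and hence real-analytic. Its tangent planes are harmonic because $F_{\xi_1}=F_{\xi_1\oplus\xi_2}$. By Theorem \ref{T:germs} below, a connected $M_1$ is open in $S^\circ$ for a unique $S$. This $S$ is locally constant on $M$.
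\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The case $k=0$ is clear, so let $T$ be a minimizer of dimension $k\geq1$. Since $G$ is connected, $g_\#T$ is homologous to $T$ and $\mass(g_\#T)\geq\mass(T)$. Thus Lemma \ref{L:local} applies to $\Reg T$, weighted by the multiplicity.

Let $R$ be the restriction of $T$ to a component of $\Reg T$. Its boundary is a flat $(k-1)$-chain supported in the $\mathcal H^{k-1}$-null set $\Sing T$, and so vanishes \cite[4.1.20]{F1}. As $\mass(T)=\mass(R)+\mass(T-R)$, the cycle $R$ is itself minimizing. It is therefore not homologous to zero. Integral cycles of sufficiently small mass are boundaries, so $\Reg T$ has finitely many components.

Let $S$ be the Schubert variety of this component, and regard $R$ as a cycle in $S^\circ\times Y$. For a compactly supported form $\alpha$ on $S^\circ$ and a form $\psi$ on $Y$, the local product structure gives $R(\alpha\wedge\psi)=0$ unless $\deg\alpha=\dim S$. If $\deg\alpha=\dim S-1$, it follows that
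\[
R(d\alpha\wedge\psi)=\pm R(\alpha\wedge d\psi)=0.
\]
Since $S^\circ$ is connected, there is a current $T'$ in $Y$ such that $R(\omega\wedge\psi)=T'(\psi)\int\omega$ for all compactly supported $\omega$ of top degree. That is, $R=S\times T'$. Slicing by the projection to $S^\circ$ shows that $T'$ is an integral cycle.

We have now written $T=\sum_jS_j\times T_j$, with
\[
\mass(T)=\sum_j\vol(X_{\lambda_j})\mass(T_j).
\]
Comparing homology classes gives $\sum_{\lambda_j=\lambda}[T_j]=\beta_\lambda$, and so $\sum_{\lambda_j=\lambda}\mass(T_j)\geq\least(\beta_\lambda)$. Conversely, sums of the kind in the statement exist, lie in the given class, and have mass at most $\sum\vol(X_\lambda)\least(\beta_\lambda)$. Both assertions follow.
\end{proof}

Lemma \ref{L:local} does not involve orientations, so it also applies mod $2$.

\begin{thm}\label{T:mod2}
Let $\mathcal A$ be a set of diagrams with $\dim V_\lambda=k$. The minimizers in the class $\sum_{\lambda\in\mathcal A}[X_\lambda]\in H_k(X;\Z_2)$ are exactly the unions of one Schubert variety of each type in $\mathcal A$.
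\end{thm}

\begin{proof}
We may assume that $k\geq1$. Let $T$ be a minimizer. By Lemma \ref{L:local}, a component $M$ of $\Reg T$ is open in some $S^\circ$. It is closed in $X\setminus\Sing T$, and $S^\circ\setminus\Sing T$ is connected because $\mathcal H^{k-1}(\Sing T)=0$. Hence $M=S^\circ\setminus\Sing T$. Thus $T$ is a sum of distinct Schubert varieties, and its mass is the sum of their volumes. In particular there are finitely many of them. A type occurs an odd number of times exactly when it belongs to $\mathcal A$. The mass is least precisely when these types occur once and no others occur.
\end{proof}

\section{Isolation of Schubert Planes}

We now classify the harmonic planes of $X$ and the submanifolds tangent to them. Harmonicity is preserved by $G$. Since $G=KG_o$, Theorem \ref{T:laplace} and \eqref{E:cocycle} show that the harmonic $k$-planes at $o$ form the closed $L$-invariant set
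\[
\mathcal Z=\{\xi\subseteq V;\ q(l\cdot\xi)=0\text{ for all }l\in L\}.
\]

\begin{lemma}\label{L:root}
A subspace $\xi=\bigoplus\xi_{ij}$ with $\xi_{ij}\subseteq V_{ij}$ satisfies $q(\xi)=0$ if and only if each $\xi_{ij}$ is $0$ or $V_{ij}$.
\end{lemma}

\begin{proof}
The quartics $q(\xi_{ij})$ have different multidegrees in the $n$ pairs of twin variables, so we may treat them separately. If $i\neq j$, multiplication maps the $10$-dimensional space $\operatorname{Sym}^2(V_{ij}\otimes\C)$ onto the $9$-dimensional space of forms of bidegree $(2,2)$. If $i=j$, it maps a $6$-dimensional space onto the $5$-dimensional space of binary quartics. In each case the kernel is a line. The target has no non-zero $Sp(1)^n$-invariant vector, so this line is spanned by the metric tensor of $V_{ij}$. The tensor $\sum A_r\otimes A_r$ formed from an orthonormal basis of $\xi_{ij}$ lies on this line exactly when $\xi_{ij}$ is $0$ or $V_{ij}$.
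\end{proof}

In particular $q$ vanishes on $L\cdot V_\lambda=K_o\cdot V_\lambda$, so Schubert planes are harmonic. At $V_\lambda$, the tangent space to the Grassmannian of $k$-planes in $V$ is
\[
\Hom(V_\lambda,V/V_\lambda)=\Hom(V_\lambda,V_\lambda^\perp).
\]
Let $\T_\lambda$ be the subspace tangent to the orbit $L\cdot V_\lambda$. It consists of the maps induced by elements of $\mathfrak l$.

\begin{lemma}\label{L:tangent}
The common kernel $\T$ of the differentials at $V_\lambda$ of the maps $\xi\mapsto q(l\cdot\xi)$, $l\in L$, equals $\T_\lambda$.
\end{lemma}

\begin{proof}
The space $\T$ contains $\T_\lambda$ and is invariant under the stabilizer of $V_\lambda$ in $L$. We complexify throughout. Then $\T$ is invariant under $\tau\mapsto N\tau-\tau N$ for $N=u_d\partial_e$, whenever $d\leq e$ lie in the same block.

For a monomial $m=u_au_b$ put $m'=u_{a'}u_{b'}$. The metric tensor of $V_\lambda$ is the sum of those of its summands $V_{ij}$, and each of these is invariant under the diagonal torus of $Sp(n)$. It therefore has the form $\sum\kappa_m\,m'\otimes m$ with all $\kappa_m\neq0$. Differentiating $q$ itself, we find that every $\tau\in\T$ satisfies
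\begin{equation}\label{E:lin}
\sum_m\kappa_m\,m'\,\tau(m)=0,
\end{equation}
where $m$ runs over the monomials of $V_\lambda$.

The space $\T$ is spanned by weight vectors for the operators $u_a\partial_a$. A weight vector $\tau$ sends each $m$ to a multiple of $wm$, for a fixed Laurent monomial $w\neq1$ of degree zero. If $w=u_cu_d/u_au_b$ in lowest terms, then $\tau(m)=0$ unless $m=u_au_b$, and \eqref{E:lin} forces $\tau=0$. So no weight of this form occurs in $\T$.

It remains to consider $\tau\neq0$ with $w=u_c/u_b$. Then $b$ and $c$ lie in the same block. Let $E\in\T_\lambda$ be induced by $u_c\partial_b$, and put
\[
I=\{d;\ bd\in\lambda,\ cd\in\lambda^{\mathrm c}\}.
\]
This set lies in one block and is closed under taking twins. We have $\tau(u_bu_d)=t_dE(u_bu_d)$ for $d\in I$, and both maps vanish on the other monomials of $V_\lambda$. We must show that $t_d$ is independent of $d$.

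The coefficient of $u_{b'}u_cu_du_{d'}$ in \eqref{E:lin} gives a linear relation between $t_d$ and $t_{d'}$ with non-zero coefficients. Since $E$ also satisfies \eqref{E:lin}, this relation is $t_d=t_{d'}$.

Now let $d<e$ be elements of $I$ that are not twins. Passing to twins if necessary, we may assume that $d\neq b$ and $e\neq c$. Put $\tau_1=\tau-t_eE$ and $N=u_d\partial_e$. The element $N\tau_1-\tau_1N$ of $\T$ has weight $u_cu_d/u_bu_e$, which is in lowest terms, so it is zero. Evaluating it on $u_bu_e$ gives $\tau_1(u_bu_d)=0$. That is, $t_d=t_e$.
\end{proof}

\begin{prop}\label{P:planes}
Every harmonic plane tangent to $X$ is a Schubert plane.
\end{prop}

\begin{proof}
By Lemma \ref{L:tangent} and the implicit function theorem, near $V_\lambda$ the set $\mathcal Z$ lies in a submanifold of the same dimension as $L\cdot V_\lambda$. Hence each orbit $L\cdot V_\lambda$ is open in $\mathcal Z$. It is therefore enough to show that for $\xi\in\mathcal Z$ the closure of $L\cdot\xi$ contains some $V_\lambda$.

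Regard $\xi$ as a simple $k$-vector and let $W\subseteq\Lambda^kV$ be the span of its orbit. Take $D=\operatorname{diag}(\delta_1,\dots,\delta_n)\in\mathfrak l$, where the real numbers $\delta_1>\dots>\delta_n$ are rationally independent. Some $l\cdot\xi$ has a non-zero component in the top eigenspace of $D$ on $W$. As $t\to\infty$, the normalized vectors $e^{tD}l\cdot\xi$ converge to a simple vector $\eta$ in this eigenspace, and its plane belongs to $\mathcal Z$.

The strictly upper triangular matrices of $\mathfrak l$ raise the eigenvalues of $D$, so they annihilate $\eta$. The plane $\eta$ is thus invariant under these matrices and under $D$. Since $D$ has the distinct eigenvalues $\delta_i+\delta_j$ on the spaces $V_{ij}$, Lemma \ref{L:root} shows that $\eta$ is a sum of some of them. Invariance under the triangular matrices shows that the corresponding pairs form a diagram.
\end{proof}

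We next compute the prolongations of $\T_\lambda$. We write $x^\perp$ for the component of $x\in V$ in $V_\lambda^\perp$.

\begin{lemma}\label{L:prolong}
Let $f:V_\lambda\to V_\lambda^\perp$ be a homogeneous polynomial map of degree at least two with $df(x)\in\T_\lambda$ for all $x$. Then $f(x)=(xyx)^\perp$ for some $y\in V$. In particular, $f=0$ if the degree exceeds two.
\end{lemma}

\begin{proof}
We complexify and use the entries of $s=xJ$. The variables are $s_{ab}=s_{ba}$ for $ab\in\lambda$, and the components of $f$ are $f_{cd}=f_{dc}$ for $cd\in\lambda^{\mathrm c}$. The hypothesis says that at each point there is a matrix $Z$ with
\begin{equation}\label{E:df}
df_{cd}=\sum_{b:\,bd\in\lambda}Z_{cb}\,ds_{bd}+\sum_{a:\,ac\in\lambda}Z_{da}\,ds_{ac}.
\end{equation}
Whenever $bd\in\lambda$ and $cd\in\lambda^{\mathrm c}$, it follows that
\begin{equation}\label{E:Z}
(1+\delta_{cd})Z_{cb}=\partial f_{cd}/\partial s_{bd}.
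\end{equation}
So the entries of $Z$ that appear in \eqref{E:df} are homogeneous polynomials.

We claim that such an entry $Z_{cb}$ involves only variables that have $c$ as an index. By \eqref{E:df}, $f_{cd}$ involves only variables with an index $c$ or $d$. Equation \eqref{E:Z} also holds with $d'$ in place of $d$. Hence the only possible exception is $s_{dd'}$, with $dd'\in\lambda$ and $c\neq d,d'$. In that case we may exchange $d$ and $d'$ so that $b\neq d'$. Then
\[
\frac{\partial Z_{cb}}{\partial s_{dd'}}=\frac{\partial^2f_{cd}}{\partial s_{bd}\,\partial s_{d'd}}=\frac{\partial Z_{cd'}}{\partial s_{bd}}.
\]
The variable $s_{bd}$ has no index $c$ and is not $s_{dd'}$. By the same observation applied to $Z_{cd'}$, the last expression vanishes. This proves the claim.

Fix $a$ and $b$, and let $P_{ab}$ be the set of $(c,d)$ with $ac\in\lambda$, $bd\in\lambda$ and $cd\in\lambda^{\mathrm c}$. It is empty unless $ab$ is admissible. For $(c,d)\in P_{ab}$, equation \eqref{E:Z} gives
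\begin{equation}\label{E:mixed}
\frac{\partial Z_{cb}}{\partial s_{ac}}=\frac{\partial Z_{da}}{\partial s_{bd}}.
\end{equation}
If $c\neq d$, then no variable has both $c$ and $d$ as indices, so the claim shows that \eqref{E:mixed} is constant. If $c=d$ we reach the same conclusion by replacing $d$ with $d'$, which leaves the left side unchanged.

Let $c_*$ and $d_*$ be the largest indices with $ac_*\in\lambda$ and $bd_*\in\lambda$. If $(c,d)$ belongs to $P_{ab}$, then so do $(c,d_*)$ and $(c_*,d_*)$. The left side of \eqref{E:mixed} is independent of $d$ and the right side is independent of $c$. So \eqref{E:mixed} takes a single value $r_{ab}$ on $P_{ab}$, and $r_{ab}=r_{ba}$. We put $r_{ab}=0$ when $P_{ab}$ is empty.

It follows that $Z_{cb}=(sr)_{cb}$ for all the entries in \eqref{E:df}, and hence that $f_{cd}=(srs)_{cd}$. The matrix $y=Jr$ lies in $V\otimes\C$, and $srs=xyxJ$. Since $f$ is real, we may replace $y$ by its real part in $V$.
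\end{proof}

\begin{thm}\label{T:germs}
A connected real-analytic submanifold $M\subseteq X$ whose tangent planes are harmonic is an open subset of $S^\circ$ for a unique Schubert variety $S$.
\end{thm}

\begin{proof}
By Proposition \ref{P:planes}, an element of $G$ moves any chosen point of $M$ to $o$ and its tangent plane to some $V_\lambda$. Near $o$, the submanifold is then the graph of an analytic map $f$ from $V_\lambda$ to $V_\lambda^\perp$ with $f(0)=0$ and $df(0)=0$.

The translations of $V$ belong to $G$, so the graph of the linear map $df(x)$ lies in $\mathcal Z$. For small $x$ it lies in the open subset $L\cdot V_\lambda$ of $\mathcal Z$. If $f_m$ is the lowest non-zero term of the Taylor series of $f$, it follows that
\[
df_m(x)=\lim_{t\to0}t^{1-m}df(tx)\in\T_\lambda.
\]
By Lemma \ref{L:prolong}, $m=2$ and $f_2(x)=(xyx)^\perp$. We apply the transformation
\[
x\mapsto x(1+yx)^{-1}=x-xyx+O(|x|^3)
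\]
from \eqref{E:maps}. The image of $M$ is the graph of a map with no quadratic term, and the same argument shows that this map vanishes.

Each point of $M$ therefore has a neighbourhood that is open in some cell $gV_\lambda$. Such a neighbourhood determines $gX_\lambda$, and $M$ is connected.
\end{proof}

\section{Proof of Theorem \ref{T:laplace}}\label{S:proof}

Of the preceding two sections we use here only the definitions, \eqref{E:cocycle} and Lemma \ref{L:root}. We express both sides of the required formula in terms of
\[
\kappa=\sum_{i,j}\re\tr(A_iA_jA_iA_j).
\]

\begin{lemma}\label{L:second}
There is a constant $C$, depending only on $X$, such that
\[
\Delta F_\xi(1)=C\tr Q-4\kappa.
\]
\end{lemma}

\begin{proof}
For $Z\in\mathfrak p$, let $h+t\dot h+\frac12t^2\ddot h+\cdots$ be the pull-back of the metric of $X$ by $e^{tZ}$, evaluated at $o$. The Gram matrix of the image of our orthonormal basis of $\xi$ is
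\[
\delta_{ij}+t\dot h(A_i,A_j)+\tfrac12t^2\ddot h(A_i,A_j)+O(t^3).
\]
Taking the square root of the determinant gives
\[
\frac{d^2}{dt^2}\Big|_{t=0}F_\xi(e^{tZ})
=\frac12\sum_i\ddot h(A_i,A_i)+\frac14\Big(\sum_i\dot h(A_i,A_i)\Big)^2-\frac12\sum_{i,j}\dot h(A_i,A_j)^2.
\]
The sum of the forms $\ddot h$ over an orthonormal basis of $\mathfrak p$ is $K_o$-invariant, and so is a multiple of $h$. This accounts for the term $C\tr Q$.

For $Z\in\mathfrak p_1$ we have $\dot h=0$, because $Z$ differs from a Killing field by a field that vanishes to second order at $o$. For $Z\in\mathfrak p_0$ we have
\[
\dot h(A_i,A_j)=2\langle ZA_i+A_iZ,A_j\rangle=-2\re\tr\big(Z(A_iA_j+A_jA_i)\big).
\]
In both families the matrix $A_iA_j+A_jA_i$ belongs to $\mathfrak p_0$. The remaining two terms therefore sum to
\[
4\Big|\sum_iA_i^2\Big|^2-2\sum_{i,j}|A_iA_j+A_jA_i|^2.
\]
On expanding, the terms $\re\tr(A_i^2A_j^2)$ cancel and $-4\kappa$ remains.
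\end{proof}

The sign comes from the next lemma, which relies on the quaternionic structure.

\begin{lemma}\label{L:square}
We have $3|q(\xi)|^2=4\tr Q^2+4\kappa$.
\end{lemma}

\begin{proof}
Put $s_i=A_iJ$ and $t_{abcd}=\sum_i(s_i)_{ab}(s_i)_{cd}$. As the $s_i$ are symmetric, the symmetric tensor of $q(\xi)$ is
\[
\tfrac13(t_{abcd}+t_{acbd}+t_{adbc}).
\]
We have $s_i\bar s_j=s_is_j^*=-A_iA_j$. Each of the three tensors in the bracket has squared norm
\[
\sum_{i,j}\big(\tr_\C(s_i\bar s_j)\big)^2=4\tr Q^2,
\]
and the inner product of any two of them is
\[
\sum_{i,j}\tr_\C(s_i\bar s_js_i\bar s_j)=2\kappa.
\]
Hence $9|q(\xi)|^2=12\tr Q^2+12\kappa$.
\end{proof}

The two lemmas give
\[
\Delta F_\xi(1)=C\tr Q+4\tr Q^2-3|q(\xi)|^2.
\]
To find $C$ we take $\xi=V$. The integral of $F_{T_xX}(g)$ over $X$ is $\vol(X)$ for every $g$, and $\Delta F_{T_xX}(1)$ is independent of $x$. So $\Delta F_V(1)=0$. Here $Q=1$, and $q(V)=0$ by Lemma \ref{L:root}. Thus $C=-4$, and Theorem \ref{T:laplace} is proved.

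\section{Invariant Calibrations}

The \emph{comass} $\|\phi\|$ of a $k$-form is its largest value on a unit simple $k$-vector. A closed form of comass one \emph{calibrates} the cycles on whose tangent planes it equals one, and these minimize mass even among real currents \cite{HL}. The $K$-invariant forms on $X$ are parallel, and each real cohomology class contains exactly one. We write $\xi_\lambda$ for the unit simple vector of the oriented plane $V_\lambda$.

\begin{thm}\label{T:comass}
For every invariant $k$-form $\phi\neq0$ on $X$,
\[
\|\phi\|=\max\{|\phi(\xi_\lambda)|;\ \dim V_\lambda=k\},
\]
and the comass is attained only on Schubert planes. The numbers $\phi(\xi_\lambda)$ can be prescribed arbitrarily. Every minimizing integral cycle in $X$ is calibrated by an invariant form.
\end{thm}

\begin{proof}
Let $\mathcal L$ denote the Lie derivative. The form $\sum_Z\mathcal L_Z^2\phi$, summed over an orthonormal basis of $\mathfrak p$, is invariant and exact, so it vanishes. Thus $g\mapsto\phi(g_*\xi)$ is a harmonic function on $K\backslash G$ for every $k$-vector $\xi$. If $\xi$ is a unit simple vector with $\phi(\xi)=\|\phi\|$, then
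\[
g\mapsto\|\phi\|F_\xi(g)-\phi(g_*\xi)
\]
is non-negative, superharmonic and zero at $1$. It therefore vanishes identically. So $\xi$ is harmonic, and it is a Schubert plane by Proposition \ref{P:planes}. As the Schubert planes of each type form a $K$-orbit, the formula follows.

The tangent planes of the connected cell $V_\lambda$ are Schubert planes of type $\lambda$, so $\phi$ takes the constant value $\phi(\xi_\lambda)$ on them. Hence
\[
\int_{X_\lambda}\phi=\phi(\xi_\lambda)\vol(X_\lambda).
\]
The classes $[X_\lambda]$ form a basis, so these integrals can be prescribed. Finally, for a class $\sum c_\lambda[X_\lambda]$ we choose $\phi(\xi_\lambda)=\operatorname{sign}c_\lambda$. This form has comass at most one, and its value on the class is the least mass found in Theorem \ref{T:main}.
\end{proof}

For the Grassmannian the least masses can be made explicit. A diagram is then a Young diagram in a $p\times(n-p)$ rectangle.

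\begin{prop}
Scale the metric of $\Gr_p(\Ham^n)$ so that it equals $\tr(z^*z)$ at $o$. Then
\[
\vol(X_\lambda)=\prod_h\frac{\pi^2}{2h(2h+1)},
\]
where $h$ runs over the hook lengths of the boxes of $\lambda$.
\end{prop}

\begin{proof}
Take the Iwasawa decomposition $G=KAN$ in which $AN$ fixes $o$ and acts on $T_oX$ through upper triangular matrices of $L$, and write $g\in K\exp(H(g))N$. The roots have multiplicity four; let $\rho$ be half the sum of the positive ones, counted with multiplicity. The translations by $V_\lambda$ form the group $\bar N\cap w^{-1}Nw$ for a permutation $w$. The boxes of $\lambda$ correspond to the roots $\alpha>0$ with $w\alpha<0$, and the hook length $h$ is the height of $-w\alpha$.

Since $AN$ preserves the plane $V_\lambda$, we have $F_{V_\lambda}(g)=e^{-(\rho+\nu)(H(g))}$ with $\nu=-w^{-1}\rho$. The volume of $X_\lambda$ is the integral of this function over $\bar N\cap w^{-1}Nw$. By the Gindikin--Karpelevich formula \cite[Chapter IV, \S6]{He}, this integral is the product over the same roots of
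\[
\int_\Ham(1+|z|^2)^{-2-\sigma}\,dz=\frac{\pi^2}{\sigma(\sigma+1)},\qquad
\sigma=\frac{\langle\nu,\alpha\rangle}{\langle\alpha,\alpha\rangle}=2h.\qedhere
\]
\end{proof}

\section{Rigidity of Sub-Grassmannians and Subgroups}\label{S:smooth}

We finish by returning to smooth submanifolds. We call $S\subseteq X$ \emph{standard} if it is a sub-Grassmannian $\{W;\ E\subseteq W\subseteq E'\}$ of $\Gr_p(\Ham^n)$, or a two-sided translate of $Sp(r)\subseteq Sp(n)$. Standard submanifolds are totally geodesic Schubert varieties. They include points and $X$ itself.

\begin{thm}
Let $M\subseteq X\times Y$ be a closed connected minimal submanifold with $\vol(gM)\geq\vol(M)$ for all $g\in G$ near the identity. Then $M=S\times M'$, where $S$ is standard and $M'$ is a minimal submanifold of $Y$. In particular, the closed connected submanifolds of $X$ that are local minima of volume are exactly the standard ones.
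\end{thm}

\begin{proof}
Let $S$ be given by Lemma \ref{L:local}. The projection $M\to S^\circ$ is open and has compact image, so $S^\circ$ is compact and equals $S$. For each $y\in Y$, the set $M\cap(S\times\{y\})$ is open and closed in $S\times\{y\}$. Hence $M=S\times M'$.

The stabilizer of $S$ acts transitively on $S=S^\circ$. It contains a minimal parabolic subgroup $B$, so it is the stabilizer of a partial flag, which is isotropic in the case of $Sp(n)$. The variety $S$ contains the zero-dimensional $B$-orbit $W_0$, which is a member of the complete flag of $B$. In the Grassmannian, the orbit of $W_0$ consists of all $W$ lying between two consecutive members of the partial flag, where we count $0$ and $\Ham^n$ as members. In $Sp(n)$, it consists of the maximal isotropic subspaces that contain the largest member. These are the elements of $Sp(n)$ with a prescribed restriction to a subspace of $\Ham^n$. In both cases $S$ is standard.

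Conversely, standard submanifolds minimize volume by Theorem \ref{T:main}.
\end{proof}

\begin{cor}
Let $Y$ be a compact symmetric space, let $y\in Y$, and let $S\subseteq X$ be standard. Every minimal immersion that is sufficiently $C^3$-close to the inclusion of $S\times\{y\}$ in $X\times Y$ has image $kS\times\{y'\}$ for some $k\in K$ and $y'\in Y$.
\end{cor}

\begin{proof}
The image is the graph of a $C^{2,\alpha}$-small normal field $\zeta$. The ambient metric is real-analytic, so Simon's inequality \cite[Theorem 3]{S} bounds a positive power of $|\vol(\operatorname{graph}\zeta)-\vol(S)|$ by a multiple of the $L^2$ norm of the mean curvature. The image therefore has volume $\vol(S)$. It is homologous to $S\times\{y\}$, so it is a minimizer and Theorem \ref{T:main} applies.
\end{proof}

When $S=X$ is a quaternionic projective space, this is the isolation statement of \cite{C} for that factor.

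\end{document}
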